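\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1. #2}}

\begin{document}

\title{On the Inviscid and Averaged Limits of a Single Vortex Sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In the plane, the averaged Navier-Stokes, or second-grade fluid, equations are
\begin{equation}\label{avg}
\begin{array}{c}
\partial_t(1-\alpha^2\triangle)u-\nu\triangle u
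+\bigl[\curl(1-\alpha^2\triangle)u\bigr]u^\perp=-\operatorname{grad}p,\\
\dv u=0 .
\end{array}
\end{equation}
They contain the Navier-Stokes equations ($\alpha=0$), the averaged Euler
equations ($\nu=0$), and the Euler equations ($\alpha=\nu=0$). Shkoller
\cite{S} proved that the limit $\nu\to0$ is regular for fixed $\alpha>0$, and
pointed out that the averaged Euler equations are a case of Chorin's vortex
blob method. They have a unique global solution for every finite measure of
potential vorticity \cite{OS}. Thus (\ref{avg}) offers two canonical ways to
evolve a {\it vortex sheet datum}, meaning a divergence-free $u_0\in L^2$ whose
vorticity is a finite measure. One would like to know whether either of them
describes an ideal fluid when its parameter tends to zero.

This question goes back to DiPerna and Majda \cite{DM1}, \cite{DM2}. They showed
that kinetic energy may concentrate in such limits, and asked whether the limit
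nevertheless solves the Euler equations. The answer is yes if the vorticity has
one sign. This was proved by Delort \cite{Del} for smoothed data, by Majda
\cite{Maj} for vanishing viscosity, by Liu and Xin \cite{LX} for vortex blobs,
and by Bardos, Linshiz and Titi \cite{BLT} for the averaged Euler equations; see
also \cite{Sch}. It is also yes for integrable vorticity \cite{VW}. For measures
of both signs the question has remained open (see \cite{Lan}). Weak solutions
with such data have been sought by other means \cite{MS}, \cite{Li}, but that is
a different problem from identifying the limits of (\ref{avg}).

We show that the answer is no. There is a {\it single} vortex sheet datum,
independent of $\nu$ and $\alpha$, whose unforced Navier-Stokes solutions have a
weak limit that does not solve the Euler equations. In fact, after an
arbitrarily short prescribed time, every sufficiently small smooth motion that
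respects the conservation of linear and angular momentum is one of its limits.
The same datum does the same for the averaged Euler equations and for smoothed
data. No other choice of model can help, since the theorem applies to every
approximation scheme that is consistent on smooth data and weakly continuous.

Our method rests on the following mechanism. Two vortices of circulations
$\pm\Gamma$, a distance $h$ apart, carry momentum $\Gamma h$ at speed
$\Gamma/2\pi h$. When this dipole bounces between two weaker vortices, it pushes
them apart like a strut, with a force that does not depend on $h$. The
scattering is so sensitive that any sequence of bounces can be encoded in the
initial datum. One dipole of vanishing energy can therefore steer a cloud of
vortices along any approximate solution whose error is small enough. The datum
so obtained can then be refined again, and a category argument makes one datum
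work at infinitely many values of the parameter.

Several ingredients are borrowed. The approximate solution of
Section~\ref{lamb} follows Bru\`e, Colombo and Kumar \cite{BCK}, who produce a
Reynolds stress as the time average of moving Lamb dipoles, and it stores energy
in a phantom vortex of the kind found in \cite{DM1}. Three-vortex scattering is
classical \cite{Ar}. Dorsz and Glass \cite{DG} control point vortices by
prescribing the path of one of them; here no path may be prescribed. The duality
in Section~\ref{struts} is that of truss theory \cite{BGS}. The confinement of
vortex cores by their energy follows \cite{MP} and especially Meyer \cite{Mey}.
The use of Baire's theorem is modeled on De Lellis and Sz\'ekelyhidi \cite{DS}.

\medskip
\noindent{\bf Further Notation.}
We write $x^\perp=(-x_2,x_1)$, $K(x)=x^\perp/(2\pi|x|^2)$, and $\|\cdot\|_p$ for
the norm of $L^p(\R^2)$; $\|\cdot\|_1$ also denotes the total variation of a
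measure. Matrices carry the operator norm, and $B_\rho$ is the disc of radius
$\rho$ about the origin. A field $g(|x|)x^\perp$ is called {\it circular}. It is
a steady Euler flow.

The {\it moments} of a function are its integrals against $1$, $x_1$, $x_2$ and
$|x|^2$. For $b\in C_c^\infty$ with vanishing moments we set
$$
\|b\|_*=\inf\{\|R\|_1 \mid R\in C_c^\infty \text{ is a symmetric tensor, }
\curl\dv R=b\}.
$$
This is finite by Lemma~\ref{stress} below. Weak convergence of bounded
sequences of divergence-free fields in $L^2$ is metrized by a fixed distance
$d$.

\section{Main Results}

A {\it path} on $[0,T]$ is a field $u=K*\omega$, where
$\omega\in C_c^\infty([0,T]\times\R^2)$ has integral zero and moments
independent of $t$. Its {\it defect} is
$$
\dd_u(t)=\|\partial_t\omega+u\cdot\nabla\omega\|_* ,
$$
the least Reynolds stress needed to sustain it. The defect vanishes exactly for
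Euler solutions. Given $E,M>0$, a path is {\it admissible} if
\begin{equation}\label{adm}
\|u(t)\|_2^2+C_0\,\dd_u(t)<E,\qquad
\|\omega(t)\|_1+C_0\sqrt{\dd_u(t)}<M
\end{equation}
for all $t$. The absolute constant $C_0$ is fixed in Section~\ref{lamb}. Every
path is admissible for large $E$ and $M$.

Let ${\mathcal D}$ be the set of vortex sheet data with $\|u_0\|_2^2\le E$ and
$\|\curl u_0\|_1\le M$. It is compact for $d$. A {\it regularization} is a
sequence of maps $S_k$, assigning to each $u_0\in{\mathcal D}$ a weakly
continuous curve $S_ku_0$, $0\le t\le T$, of divergence-free fields in a fixed
ball of $L^2$, such that
\begin{itemize}
\item[(R1)] each $S_k$ is continuous from $({\mathcal D},d)$ to the curves, with
the distance $\sup_t d$;
\item[(R2)] if $\curl u_0\in C_c^\infty$, then $S_ku_0$ converges in this
distance to the Euler solution with datum $u_0$.
\end{itemize}

\begin{prop}\label{schemes}
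Let $\nu_k,\alpha_k,\eps_k$ be positive and tend to zero. The following are
regularizations:
\begin{itemize}
\item[(a)] the Navier-Stokes equations with viscosity $\nu_k$ and initial
velocity $u_0$;
\item[(b)] the averaged Euler equations with parameter $\alpha_k$ and initial
potential vorticity $\curl u_0$;
\item[(c)] the Euler equations, or (\ref{avg}) with parameters
$\alpha_k\le\eps_k$ and $\nu_k$, with initial velocity $u_0$ mollified at scale
$\eps_k$.
\end{itemize}
\end{prop}

Our main theorem says that one datum has every admissible continuation among its
limits.

\begin{thm}\label{Thm1}
Let $0<\tau<T$, let $\bar u$ be an admissible path on $[0,\tau]$, and let
countably many regularizations be given. Every weak neighborhood of $\bar u(0)$
contains a vortex sheet datum $u_0\in{\mathcal D}$ with the following property.
For each of the regularizations, and for every admissible path $v$ on $[0,T]$
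which equals $\bar u$ on $[0,\tau]$, there is a sequence $k_n\to\infty$ such that
$$
S_{k_n}u_0(t)\rightharpoonup v(t)\quad\text{weakly in }L^2,
\text{ uniformly for } t\in[\tau,T].
$$
\end{thm}

\begin{cor}\label{Cor1}
Let $0<\tau<T$. There is a vortex sheet datum $u_0$ such that the following
holds for each scheme in Proposition~\ref{schemes}. If
$v\in C_c^\infty((\tau,T]\times\R^2)$ is divergence-free and
$\int x^\perp\cdot v\,dx=0$ for all $t$, then every sufficiently small multiple
of $v$ is a subsequential weak limit of the approximate solutions on $[\tau,T]$.
In particular, the vanishing viscosity limit and the limit $\alpha\to0$, taken
along suitable sequences, are not weak solutions of the Euler equations.
\end{cor}

\begin{proof}
Take $\bar u=0$. The moments of $\curl v$ vanish and $\dd_{\kappa v}=O(\kappa)$,
so $\kappa v$ is admissible for small $\kappa$. If $v\ne0$ is circular, then it
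depends on time and is not an Euler solution. The energy bound provides a
further subsequence that converges weakly on all of $[0,T]\times\R^2$.
\end{proof}

Hence the sign hypothesis cannot be dropped from the convergence theorems of
\cite{Del}, \cite{Maj} and \cite{BLT}. Fields independent of $x_3$ give the same
conclusion for the three-dimensional Navier-Stokes equations on
$\R^2\times(\R/{\mathbb Z})$. Such data can also be found near every smooth one.

\begin{cor}\label{Cor2}
Let $u_*\in L^2$ be divergence-free with $\curl u_*\in C_c^\infty$, and let
$\theta,T>0$. There is a vortex sheet datum with $\|u_0-u_*\|_2\le\theta$ and
$\|\curl u_0\|_1\le\|\curl u_*\|_1+\theta$ for which each scheme in
Proposition~\ref{schemes} has a subsequential weak limit that is not a weak
solution on $(0,T)$.
\end{cor}

\begin{proof}
Let $\bar u$ be the Euler solution issuing from $u_*$, and take
$E=\|u_*\|_2^2+\theta^2/2$, $M=\|\curl u_*\|_1+\theta$, $\tau=T/2$. If
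$u_0\in{\mathcal D}$ is weakly close to $u_*$, then $\|u_0-u_*\|_2\le\theta$.
Let $v=\bar u+\kappa\chi(t)v_0$, where $v_0\ne0$ is smooth, circular, compactly
supported and of zero angular momentum, and $\chi\in C_c^\infty(\tau,T)$ has a
simple zero. For small $\kappa$ this path is admissible, and its defect is
positive at that zero.
\end{proof}

We do not claim that these data are typical; generic data in $L^2$ behave well
\cite{Gal}. Our vorticity is not shown to lie on a curve, or to have compact
support. The theorem concerns subsequences, and leaves open whether some other
subsequence converges to a weak solution. The phenomenon also differs from the
nonuniqueness with vorticity in $L^1\cap L^p$ of \cite{Co}, \cite{HQSZ}, a class
in which limits remain weak solutions.

Theorem~\ref{Thm1} rests on a construction of exact solutions. Part (c) is what
allows the construction to be iterated on one datum.

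\begin{thm}\label{Thm2}
Let $\bar u=K*\bar\omega$ be an admissible path on $[0,T]$. There are smooth
Euler solutions $u_n$, with compactly supported vorticities $\omega_n$, such that
\begin{itemize}
\item[(a)] $\|u_n\|_2^2\to E$, $\|\omega_n\|_1\le M$, and $\omega_n(0)$ has the
same moments as $\bar\omega(0)$;
\item[(b)] $u_n(t)\rightharpoonup\bar u(t)$ weakly in $L^2$, uniformly on
$[0,T]$;
\item[(c)] $\|\omega_n(0)-\bar\omega(0)\|_*\to0$ and
$\|u_n(0)-\bar u(0)-Z_n\|_2\to0$, where the $Z_n\in C_c^\infty$ are circular and
$\|Z_n\|_1\to0$.
\end{itemize}
\end{thm}

\section{Review of stresses, point vortices, and continua}

Let $\BB_0$ be Bogovskii's operator on a disc (\cite{Ga}, Section III.3). It
satisfies $\dv\BB_0g=g$ when $\int g=0$, preserves $C_c^\infty$, and is bounded
from $W_0^{k,p}$ to $W_0^{k+1,p}$ for $k\ge0$ and $1<p<\infty$. Its kernel is
continuous off the diagonal and bounded by $C/|x-y|$. Hence it is bounded from
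$L^1$ to $L^{3/2}$, and it sends bounded sequences in $L^1$ which tend to zero
as distributions to null sequences in $L^{3/2}$.

\begin{lemma}\label{stress}
{\rm(i)} To each $b\in L^1(B_\rho)$ with vanishing moments one can assign
linearly a symmetric tensor $\BB b$, supported in $\overline{B_\rho}$, with
$$\curl\dv\BB b=b,\qquad\|\BB b\|_1\le C\rho^2\|b\|_1 .$$
The map $\BB$ preserves $C_c^\infty(B_\rho)$, also with parameters. If $b_n$ is
bounded in $L^1$ and tends to zero as distributions, then $\|\BB b_n\|_1\to0$.

{\rm(ii)} Let $\Sigma$ be smooth and symmetric, with
$\nabla^k\Sigma=O(|x|^{-4-k})$ for $k\le2$. If $b=\curl\dv\Sigma$ has compact
support and vanishing moments, then $\|b\|_*\le\|\Sigma\|_1$.
\end{lemma}

\begin{proof}
(i) By scaling let $\rho=1$. Two applications of $\BB_0$ give
$b=\partial_i\partial_jG_{ij}$ with $G$ symmetric. Since
$2\int\operatorname{tr}G=\int|x|^2b=0$, a third gives
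$\operatorname{tr}G=2\dv g$. Then
$$
b=(\partial_1^2-\partial_2^2)\bigl[\tfrac12(G_{11}-G_{22})
+\partial_1g_1-\partial_2g_2\bigr]
+2\partial_1\partial_2\bigl[G_{12}+\partial_2g_1+\partial_1g_2\bigr].
$$
Compare with
$\curl\dv R=(\partial_1^2-\partial_2^2)R_{12}+\partial_1\partial_2(R_{22}-R_{11})$.

(ii) If $\chi_\rho$ is a cutoff at a large radius $\rho$, then
$b-\curl\dv(\chi_\rho\Sigma)$ has vanishing moments and $L^1$ norm
$O(\rho^{-4})$. Apply (i) and let $\rho\to\infty$.
\end{proof}

For point vortices of circulations $\gamma_j$ at positions $x=(x_j)$, set
$$
u_j(x)=\sum_{i\ne j}\gamma_iK(x_j-x_i),\qquad
H(x)=-\frac1{4\pi}\sum_{i\ne j}\gamma_i\gamma_j\log|x_i-x_j| .
$$
The momentum of vortex $j$ is $-\gamma_jx_j^\perp$. An external force $F_j$
gives it the velocity $u_j+F_j^\perp/\gamma_j$.

Fix a smooth, radially nonincreasing probability density $\varpi$ supported in
$B_1$. A {\it core} at $x_j$ is the vorticity
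$\gamma_j\eps^{-2}\varpi((x-x_j)/\eps)$. In the Euler solution issuing from a
sum of cores, each core is transported, and we write $x_j(t)$ for its centroid.
The centroids depend continuously on $t$ and on the initial positions. The next
result is proved in Appendix~\ref{app}.

\begin{prop}\label{cores}
There is an absolute constant $K_0$ with the following property. Let $P\ge2$
and $\eps\le P^{-K_0}$, and take at most $P$ cores with
$P^{-1}\le|\gamma_j|\le P$. As long as $t\le P$ and the mutual distances of the
centroids stay in $[P^{-1},P]$, each core stays within $\eps^{1/4}$ of its
centroid, and
$$|\dot x_j-u_j(x)|\le\eps,\qquad|H(x(t))-H(x(0))|\le\eps .$$
\end{prop}

A {\it continuum} is a nonempty compact connected metric space. We need two
standard facts.
\begin{itemize}
\item[(T1)] If a continuous real function on a continuum takes the values $a<b$,
then on some subcontinuum its range is exactly $[a,b]$.
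\item[(T2)] (Browder \cite{Br}) If $Q$ is a cube and $g:[-1,1]\times Q\to Q$ is
continuous, then $\{(c_0,c)\mid g(c_0,c)=c\}$ contains a continuum that meets
both $\{c_0=-1\}$ and $\{c_0=1\}$.
\end{itemize}

\section{Proof of Theorem \ref{Thm1}}

We assume Theorem~\ref{Thm2} for now. Let ${\mathcal A}$ be the set of
admissible paths on $[0,\tau]$ which equal $\bar u$ near $t=\tau$. Let $X$ be
the closure in $({\mathcal D},d)$ of their initial values. This is a compact
metric space containing $\bar u(0)$.

Take $u=K*\omega\in{\mathcal A}$ and continue it by a path $v$ as in the
theorem. The result is admissible for some $E'<E$ and $M'<M$. Let $u_n$ be the
solutions given by Theorem~\ref{Thm2} for this path and these constants.

\step{1}{For large $n$, $u_n(0)$ is the initial value of a path in
${\mathcal A}$.}
We first remove the defect near $t=0$. Let $b$ be the value of
$\partial_t\omega+u\cdot\nabla\omega$ at $t=0$. For small $\tau_0$, choose a
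smooth $\psi=O(\tau_0)$ which vanishes at $0$ and on $[\tau/2,\tau]$, with
$\psi'=1$ on $[0,\tau_0]$, $0\le\psi'\le1$ on $[\tau_0,2\tau_0]$, and
$\psi'=O(\tau_0)$ afterwards. Put $\hat u=u-\psi\,K*b$. By
Lemma~\ref{stress}(i),
$$
\dd_{\hat u}\le\dd_u+C\tau_0\ \text{ on }[0,\tau],\qquad
\dd_{\hat u}\le C\tau_0\ \text{ on }[0,\tau_0].
$$
So $\hat u\in{\mathcal A}$ when $\tau_0$ is small.

Let $y_n=u_n(0)-u(0)$. Let $\chi$ be a cutoff supported in $[0,\tau_0)$, with
$0\le\chi\le1=\chi(0)$, and set $\tilde u_n=\hat u+\chi(t)y_n$. This is a path
by Theorem~\ref{Thm2}(a). It starts at $u_n(0)$ and equals $\hat u$ after time
$\tau_0$. Since $y_n\rightharpoonup0$ and $\|y_n\|_2^2\to E'-\|u(0)\|_2^2$, on
$[0,\tau_0]$ we have
$$
\|\tilde u_n\|_2^2\le E'+C\tau_0+o(1),\qquad
\|\curl\tilde u_n\|_1\le M'+C\tau_0 .
$$
For the second bound, write the vorticity as
$\chi\omega_n(0)+(1-\chi)\omega(0)+O(\tau_0)$. Since $Z_n$ is a steady flow,
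Lemma~\ref{stress}(ii) gives
$$
\dd_{\tilde u_n}\le\dd_{\hat u}+|\chi'|\,\|\curl y_n\|_*
+2\|\hat u\otimes y_n\|_1+\|y_n\otimes y_n-Z_n\otimes Z_n\|_1 .
$$
By Theorem~\ref{Thm2}(c), the last three terms tend to zero. If we fix $\tau_0$
small in terms of $E-E'$ and $M-M'$, then $\tilde u_n\in{\mathcal A}$ for large
$n$.

\step{2}{Category.}
For a regularization $(S_k)$, a path $v$ as above, and an integer $r$, let
$$
G=\Bigl\{u_0\in X\ \Big|\ \sup_{[\tau,T]}d\bigl(S_ku_0(t),v(t)\bigr)<1/r
\text{ for some }k\ge r\Bigr\}.
$$
This set is open by (R1). By Step 1, Theorem~\ref{Thm2}(b) and (R2), it contains
$u_n(0)$ for large $n$. Since $u_n(0)\rightharpoonup u(0)$ and
$u\in{\mathcal A}$ was arbitrary, $G$ is dense. The paths $v$ form a separable
subset of $C([\tau,T];L^2)$. Intersect the sets $G$ over a countable dense
family of paths, over all $r$, and over the given regularizations. By Baire's
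theorem the intersection is dense in $X$, and each of its elements has the
required property. \qed

\section{An approximate solution made of Lamb dipoles}\label{lamb}

From here through Section~\ref{proof2}, the data $\bar u,E,M,T$ of
Theorem~\ref{Thm2} are fixed and $\lambda$ is a large parameter. Constants may
depend on these data, but never on $\lambda$. Let $e_1,e_2$ be the standard basis
and $e_{3,4}=(e_1\pm e_2)/\sqrt2$.

\begin{prop}\label{approx}
There are concentric discs $B'\Subset B$ and a number $M_1<M$ with the following
property. For large $\lambda$ there are smooth $\omega$, $f$ and
$a_1,\dots,a_4\ge0$ on $[0,T-\lambda^{-1}]\times\R^2$, supported in $B'$, such
that $\int\omega=0$ and, with $U=K*\omega$,
\begin{equation}\label{flux}
\partial_t\omega+\dv(\omega U+F^\perp)=0,\qquad
F=f-\sum_k(e_k\cdot\nabla a_k)e_k .
\end{equation}
Their derivatives of any fixed order are bounded by $\lambda^C$, and at each time
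\begin{gather}
\|f\|_1+\sum_k\|a_k\|_1\le\lambda^{-1},\qquad
\bigl|\|U\|_2^2-E\bigr|\le\lambda^{-1},\qquad\|\omega\|_1\le M_1,\label{small}\\
\Bigl|\int(\omega-\bar\omega)\varphi\Bigr|\le\lambda^{-1}\|\nabla\varphi\|_\infty
\quad\text{for all }\varphi.\label{weakly}
\end{gather}
Moreover $\|U(0)-\bar u(0)-Z\|_2\to0$, where $Z\in C_c^\infty$ is circular and
$\|Z\|_1\to0$.
\end{prop}

\begin{proof}
Equation (\ref{flux}) says $\partial_t\omega+\dv(\omega U)=\curl F$. An error in
the vorticity flux is therefore the same as a force with the same $L^1$ norm.

\step{1}{The stress.}
If $R$ is symmetric and $g\ge|R|$, then the nonnegative functions
\begin{equation}\label{decomp}
a_{1,2}=g\pm\tfrac12(R_{11}-R_{22}),\qquad a_{3,4}=g\pm R_{12}
\end{equation}
satisfy $\sum a_k=4g$. Also $R-\sum a_ke_k\otimes e_k$ is a multiple of the
identity, which $\curl\dv$ annihilates. Fix a small $\theta>0$. By
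Lemma~\ref{stress}(i), a partition of unity in time, and (\ref{decomp}), there
are smooth compactly supported $\bar a_k\ge0$ with
$\sum\|\bar a_k(t)\|_1\le4\dd_{\bar u}(t)+\theta$ and
$$
\partial_t\bar\omega+\dv(\bar\omega\bar u)=-\curl\dv\bar R,\qquad
\bar R=\sum\bar a_ke_k\otimes e_k .
$$

\step{2}{The dipoles.}
Let $\Omega$ be the vorticity of the Lamb dipole of radius and speed one (see
\cite{BCK}, Section 2). It is Lipschitz, odd, and supported in
$\overline{B_1}$, and
$$
\dv\bigl(\Omega\,(K*\Omega-e_1)\bigr)=0,\qquad\int x\,\Omega\,dx=2\pi e_2 .
$$
We set $C_0=\max\bigl(4\|K*\Omega\|_2^2/\pi,\ 2\|\Omega\|_1/\sqrt\pi\bigr)$. Fix
$\beta\in C_c^\infty(0,1)$ with $0\le\beta\le1$ and $\int\beta^2=1/2$.

Divide time into cycles of length $\lambda^{-50}$. Let $x_j$ run over the points
of $\lambda^{-6}{\mathbb Z}^2$ in a fixed disc containing the supports of the
$\bar a_k$. In the cycle starting at $t_*$, put
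$$
w_{jk}=\lambda^{-12}\bar a_k(t_*,x_j)+\lambda^{-14},\qquad w=\sum w_{jk},
$$
and divide the cycle into slots of lengths $\tau_{jk}=\lambda^{-50}w_{jk}/w$. In
the slot $(j,k)$, let $\varsigma\in[0,1]$ be the normalized time, and set
$$
e=e_k,\quad r=\lambda^2\tau_{jk},\quad G=\sqrt{w/\pi}\,\beta(\varsigma),\quad
p=Gr,\quad \dot X=Ge/r+\bar u(t,X),
$$
with $X=x_j$ at the start of the slot. Then $c\lambda^{-62}\le r\le\lambda^{-48}$
and $|\dot p|\le C\lambda^2$. Let $\Omega^s(x)=s^{-3}\Omega_e(x/s)$, where
$\Omega_e$ is $\Omega$ rotated to travel in the direction $e$. The vorticity
$\omega_D=p\,\Omega^r(x-X)$ and its velocity $W=K*\omega_D$ satisfy
\begin{equation}\label{lambeq}
\partial_t\omega_D+\dv\bigl(\omega_D(W+\bar u(t,X))\bigr)=\dot p\,\Omega^r(x-X).
\end{equation}

\step{3}{Averaging the source.}
Let $\eta$ be a radial mollifier at scale $\lambda^{-4}$, and let
$\Theta=\curl(2\pi\eta e)$. The functions $\Omega^s$ and $\Theta$ are odd and
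have the same first moments. Apply Lemma~\ref{stress}(i) to the differences
$\Omega^s-\Omega^{2s}$, for dyadic $s$ between $r$ and $\lambda^{-4}$, and to
the last difference with $\Theta$. This gives
$$\Omega^r-\Theta=\curl\dv R_1,\qquad\|R_1\|_1\le C\lambda^{-4}.$$

Put $S=2\pi G^2\eta(x-X)\,e\otimes e$, and let $\bar S$ be its average over the
current cycle. Within a slot,
$X=x_j+\lambda^{-2}\sqrt{w/\pi}\,(\int_0^\varsigma\beta)\,e+O(\lambda^{-50})$.
Hence, up to $O(\lambda^{-46})$ in $L^1$,
$$\bar S=\sum_{j,k}w_{jk}\,\kappa_k(x-x_j)\,e_k\otimes e_k ,$$
where $\kappa_k$ is a probability density supported in $B_{C\lambda^{-2}}$ with
$\|\nabla\kappa_k\|_1\le C\lambda^4$. This is a Riemann sum of mesh
$\lambda^{-6}$ for $\sum(\bar a_k*\kappa_k)\,e_k\otimes e_k$, so
$\|\bar S-\bar R\|_1\le C\lambda^{-2}$. Define
$$
q=-p\,\Theta(x-X)-\curl\dv\int_0^t(S-\bar S)\,dt',\qquad
\omega_1=\bar\omega+\omega_D+q,\qquad U_1=K*\omega_1 .
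$$
The integral vanishes at the end of each cycle, so
$\|q\|_\infty\le C\lambda^{-34}$. Since
$G^2(e\cdot\nabla\Theta)(x-X)=\curl\dv S$, equation (\ref{lambeq}) gives
\begin{align*}
\partial_t\omega_1+\dv(\omega_1U_1)={}&\curl\dv\bigl(\dot pR_1(x-X)+\bar S-\bar R\bigr)\\
&+\curl\bigl(2\pi p\,(\bar u(t,X)\cdot\nabla\eta)(x-X)\,e\bigr)\\
&+\dv\bigl(\bar\omega W+\omega_D(\bar u-\bar u(t,X))+qU_1+(\bar\omega+\omega_D)K*q\bigr).
\end{align*}
The stress in the first line is $O(\lambda^{-2})$ in $L^1$. The force and the
flux in the other two lines are $O(\lambda^{-30})$ in $L^1$, because
$|W|\le C\min(r^{-1},r|x-X|^{-2})$. All three are supported in a fixed disc.
Furthermore,
$$
\|U_1\|_2^2\le\|\bar u\|_2^2+\|K*\Omega\|_2^2\,w/\pi+o(1),\qquad
\|\omega_1\|_1\le\|\bar\omega\|_1+\|\Omega\|_1\sqrt{w/\pi}+o(1),
$$
with $w\le4\dd_{\bar u}(t)+\theta+o(1)$. By (\ref{adm}), for small $\theta$
these two quantities stay below $E$ and $M$ by margins independent of $\lambda$.

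\step{4}{The energy.}
There are circular fields $Z_0\in C_c^\infty$ with $\|Z_0\|_2=1$ and
$\|\curl Z_0\|_1$ as small as we like: take a multiple of $K$, cut off outside
an annulus with a large ratio of radii. Fix one, and add to $U_1$ the field
$$Z=\bigl(E-\|U_1(t)\|_2^2\bigr)^{1/2}r_0^{-1}Z_0(x/r_0).$$
The $L^1$ norm of the vorticity then stays below some $M_1<M$. Both $\omega_1$
and $U_1$ are Lipschitz in $(t,x)$ with constants $\lambda^C$. So the new force
$\partial_tZ$, the new stress $Z\otimes U_1+U_1\otimes Z$, and the error in the
energy are $O(\lambda^Cr_0)$. We take $r_0$ to be a large negative power of
$\lambda$.

Finally, decompose the total stress error $R$ by (\ref{decomp}) with $g=|R|$.
Mollify the equation, in space and forward in time, at a still smaller negative
power of $\lambda$, and put the commutator into $f$. This gives (\ref{flux}) and
(\ref{small}). Estimate (\ref{weakly}) holds because $\omega_D$ and $\curl Z$
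have mean zero and are concentrated at scales $r$ and $r_0$. The last assertion
holds because $\omega_D$ and $q$ vanish at $t=0$.
\end{proof}

\section{Point vortices and struts}\label{struts}

\subsection{Sampling the approximate solution}
Fix $M_2\in(M_1,M)$ and a probability density $\chi\in C_c^\infty(B')$. On $B$,
let $\rho=(\lambda^{-2}+\omega^2)^{1/2}+c(t)\chi$, where $c(t)\ge0$ is chosen so
that $\int_B\rho=M_2$. Define
$$
\rho_\pm=\tfrac12(\rho\pm\omega),\qquad
\rho_\pm V_\pm=\tfrac12\bigl(-\BB_0\partial_t\rho\pm(\omega U+F^\perp)\bigr).
$$
Then $\rho_\pm\ge\lambda^{-C}$, and each of these densities has mass $M_2/2$.
The fields $V_\pm$ have compact support in $B$ and derivatives bounded by
$\lambda^C$, and
\begin{equation}\label{cont}
\partial_t\rho_\pm+\dv(\rho_\pm V_\pm)=0,\qquad
\rho_+V_+-\rho_-V_-=\omega U+F^\perp .
\end{equation}

For an integer $N$, put $m=M_2/2N$ and $\sigma=N^{-3}$. Call a quantity {\it
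negligible} if it is at most $\lambda^CN^{-c}$, with $C,c>0$ independent of $N$.
We take $N$ to be a power of $\lambda$ so large that the finitely many
negligible quantities in this section are below $\lambda^{-2}$.

\begin{lemma}\label{sample}
There are index sets $J_\pm$ of size $N$ and trajectories $y_j(t)\in B$ of
$V_\pm$, $j\in J_\pm$, such that at all times the $2N$ points are at least
$\sigma$ apart, and
\begin{gather}
\Bigl|m\sum_{j\in J_\pm}g(y_j)-\int_B\rho_\pm g\Bigr|
\le\lambda^CN^{-1/4}\|\nabla g\|_\infty\quad\text{for all }g,\label{quad}\\
m^2\sum_{i\ne j\in J_\pm}|y_i-y_j|^{-3/2}\le\lambda^C .\label{pairs}
\end{gather}
\end{lemma}

\begin{proof}
Choose the initial points independently, with densities proportional to
$\rho_\pm(0)$. By (\ref{cont}), at time $t$ they are independent with densities
proportional to $\rho_\pm(t)$. Divide $B$ into $O(N^{1/2})$ cells of diameter
$N^{-1/4}$. The Cauchy-Schwarz inequality shows that the best constant in
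(\ref{quad}) has expectation $O(N^{-1/4})$. The sum in (\ref{pairs}) has
expectation at most $\lambda^C$. Over a time $\lambda^{-C}$ both flows distort
distances by a factor at most $2$. Markov's inequality at $\lambda^C$ times
therefore gives both estimates for all $t$, with probability at least $3/4$.

Estimate (\ref{pairs}) separates points of the same family. At a given time, two
points of different families are within $2\sigma$ with probability at most
$\lambda^C\sigma^2$. It suffices to check $\lambda^C/\sigma$ times and $N^2$
pairs, so the probability of failure is negligible.
\end{proof}

\subsection{Anchors and struts}
Give the vortices in $J_\pm$ the circulations $\pm m$. Put
$\Gamma=\lambda^{-1/4}$, and let $L_0$ be a constant, large in terms of $M$, $T$
and $B$. We add four {\it anchors}. Two have circulation $\Gamma^2/L_0$ and base
points $\pm L_0e_1$. The other two have circulation $-\Gamma^2/L_0$ and base
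points $\pm L_0e_2$. Let $J$ index all $2N+4$ vortices. Their total circulation
is zero.

A configuration $x=(x_j)_{j\in J}$ is {\it near time $t$} if
$|x_j-y_j(t)|\le\sigma/10$ for $j\in J_\pm$ and each anchor is within $T+1$ of
its base point. Estimates (\ref{quad}) and (\ref{pairs}) then hold for the $x_j$
as well. A pair $(i,l)$ is {\it clear} if no third vortex is within $\sigma^3$
of the segment $[x_i,x_l]$.

Write $\ell=|x_l-x_i|$ and $e=(x_l-x_i)/\ell$. The {\it strut} $(i,l)$ is the
system of forces $F^{il}$ with $F^{il}_l=-F^{il}_i=\Gamma^2e/(2\pi\ell)$ and all
other entries zero. The force that would keep vortex $j\in J_\pm$ on its
trajectory is
$$F_j=-\gamma_j\bigl(\dot y_j(t)-u_j(x)\bigr)^\perp .$$
The next lemma says that, in any given direction, some strut pushes at least as
hard as these forces do.

\begin{lemma}\label{dual}
Let $x$ be near time $t$.
\begin{itemize}
\item[(a)] $|H(x)-E/2|\le\Gamma^2/100$.
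\item[(b)] Any two vortices are joined by a chain of at most $N^4$ clear pairs.
\item[(c)] For every family of vectors $(\phi_j)_{j\in J}$ that vanishes on the
anchors, there is a clear pair with
$\sum F_j\cdot\phi_j\le\sum F_j^{il}\cdot\phi_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s=N^{-1/16}$. By (\ref{quad}), every point of $B$ is within $s$ of a vortex
of $J_+$. Also, the vortices of $J_\pm$ in any disc of radius $2s$ have
negligible total absolute circulation.

(a) Truncate the logarithm at scale $s$. By the last remark and the separation
$\sigma/2$, this changes the part of $H$ due to $J_\pm$ by a negligible amount.
By (\ref{quad}), that part is $\|U\|_2^2/2$ up to a negligible error. The
anchors contribute at most $CM\Gamma^2/L_0$, with $C$ absolute.

(b) If a pair is not clear, split it at an obstructing vortex, and repeat. Each
piece has length at least $\sigma/2$, and each split adds at most $2\sigma^3$ to
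the total length. So the process stops after at most $3\ell/\sigma$ splits.

(c) Let $\Phi\ge0$ be the maximum of
$(\phi_i-\phi_l)\cdot(x_i-x_l)/|x_i-x_l|^2$ over all pairs. Pairing with the
four anchors gives $|\phi_j|\le CL_0\Phi$, with $C$ absolute. We may thus assume
$\Phi=1$. Each split in (b) changes directions by $O(\sigma^2)$. Summing along
the chain of a maximizing pair shows that the ratio is at least $1/2$ for some
clear pair. It therefore suffices to prove
\begin{equation}\label{goal}
\sum F_j\cdot\phi_j\le\Gamma^2/4\pi .
\end{equation}

\step{1}{Quadrature.}
Let $a=s^{1/4}$, and let $e$ be any unit vector. Since $\Phi=1$ and the $\phi_j$
are bounded,
\begin{equation}\label{oneside}
|x_i-x_j-ae|\le3s\quad\Longrightarrow\quad e\cdot(\phi_i-\phi_j)\le2a .
\end{equation}
For $x\in B$ let $\tilde\phi(x)=\phi_j$, where $x_j$ is a nearest vortex, and
let $\tilde\phi=0$ outside $B$. Let $\phi^*$ be its mollification at scale $s$,
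so that $\|\nabla\phi^*\|_\infty\le C/s$. By (\ref{oneside}),
$$e\cdot\phi_j\le e\cdot\phi^*(x_j-ae)+2a$$
unless $x_j$ is within $2a$ of $\partial B$. Those exceptional vortices have
negligible total absolute circulation. Let $g\ge0$ have Lipschitz norm at most
$\lambda^C$. Multiply by $mg(x_j)$, sum, apply (\ref{quad}), and then move the
shift and the mollifier onto $\rho_\pm g$. Doing the same with $-e$, we obtain
\begin{equation}\label{quad2}
m\sum_{j\in J_\pm}g(x_j)\,e\cdot\phi_j=\int_B\rho_\pm g\,e\cdot\tilde\phi
+\text{negligible}.
\end{equation}
By linearity, the sign condition on $g$ may be dropped.

\step{2}{The macroscopic force.}
Up to $O(m\lambda^C\sigma)$,
$$F_j=-\gamma_j(V_\pm-U)^\perp(x_j)+\gamma_j\bigl(u_j(x)-U(x_j)\bigr)^\perp .$$
By (\ref{quad2}) and (\ref{cont}), the first term contributes
$\int F\cdot\tilde\phi$ to (\ref{goal}), up to a negligible error. By
(\ref{oneside}), again up to a negligible error,
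$$
-\int(e_k\cdot\nabla a_k)\,e_k\cdot\tilde\phi
=\frac1a\int a_k(x)\,e_k\cdot\bigl(\tilde\phi(x+ae_k)-\tilde\phi(x)\bigr)dx
\le2\|a_k\|_1 .
$$
So the contribution is at most $C\lambda^{-1}$, by (\ref{small}).

\step{3}{The microscopic force.}
In the second term, the field of the anchors contributes at most
$CM\Gamma^2/L_0\le\Gamma^2/8\pi$. For the other vortices write
$K=(1-\chi_s)K+\chi_sK$, where $\chi_s$ is a radial cutoff to $B_{2s}$. By
(\ref{quad}), the velocity induced through $(1-\chi_s)K$ differs negligibly from
$U$. What remains is
$$
-\sum_{i<j}\gamma_i\gamma_j\,\chi_s(x_i-x_j)\,
\frac{(\phi_i-\phi_j)\cdot(x_i-x_j)}{2\pi|x_i-x_j|^2}.
$$
A pair of opposite signs contributes at most $m^2/2\pi$, because $\Phi=1$. The
sum of $m^2$ over pairs within $2s$ is negligible. The pairs of equal sign
contribute at most $\lambda^Cs^{1/2}$, by (\ref{pairs}). Since
$\lambda^{-1}\ll\Gamma^2$, this proves (\ref{goal}).
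\end{proof}

\section{Scattering of a fast dipole}\label{scatter}

Let $\Lambda$ be large and $\Lambda^{-1}\le\Gamma\le1$. We consider at most
$\Lambda$ {\it single} vortices $x_k$ with
$\Lambda^{-1}\le|\gamma_k|\le\mu_0\Gamma$, where $\mu_0$ is a small absolute
constant. There is also a dipole $z_\pm$ with circulations $\pm\Gamma$. In this
section $u_k(x)$ is the velocity induced by the singles only. Identifying $\R^2$
with ${\mathbb C}$, we write
$$
z=\tfrac12(z_++z_-),\qquad z_+-z_-=ihe^{i\theta},\qquad p=\Gamma he^{i\theta},
\qquad\zeta_k=\frac{x_k-z}{he^{i\theta}} .
$$
Thus $p$ is the momentum of the dipole, and $\zeta_k$ is the position of $x_k$
seen from it.

We write $X\lesssim Y$ for $|X|\le\Lambda^CY$ with $C$ absolute. Let $h_0$ be a
large negative power of $\Lambda$, and set $A=h_0^{-1/4}$ and
$\kappa=h_0^{1/8}$. The power is chosen so that every quantity below that is
$\lesssim\kappa$ is less than $\Lambda^{-10}$.

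All the vortices are cores, of a radius $\eps\le h_0^{10}$ for which
Proposition~\ref{cores} applies with $P=h_0^{-2}$. Their initial positions
depend continuously on a parameter in a compact metric space.

An {\it arrival at $j$} is a compact set $\ZZ$ of parameters, together with a
continuous time $t_0$ on $\ZZ$, such that the hypotheses of
Proposition~\ref{cores} hold up to $t_0$ and, at $t_0$,
$$A/4\le\operatorname{Re}\zeta_j\le4A,\qquad|\operatorname{Im}\zeta_j|\le10 .$$
A continuum in $\ZZ$ is {\it crossing} if $\operatorname{Im}\zeta_j$ takes both
values $\pm10$ on it. The passage from one arrival to the next is a {\it leg}.

\begin{prop}\label{leg}
Let $(\ZZ,t_0)$ be an arrival at $j$ with $t_0\le\Lambda$, and let $l\ne j$.
Suppose that the following hold on $\ZZ$ at time $t_0$.
\begin{itemize}
\item[(i)] $h_0/2\le h\le2h_0$.
\item[(ii)] The singles lie in $B_\Lambda$ and are at least $\Lambda^{-1}$ apart.
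No third single is within $\Lambda^{-1}$ of $[x_j,x_l]$.
\item[(iii)] Each of $e^{i\theta}$ and $e=(x_l-x_j)/\ell$, where
$\ell=|x_l-x_j|$, stays in a fixed arc of length one.
\end{itemize}
Then there is an arrival $(\ZZ',t_1)$ at $l$, with $\ZZ'\subset\ZZ$, such that
every crossing continuum in $\ZZ$ contains a crossing continuum in $\ZZ'$. On
$\ZZ'$ the singles move by $\lesssim h_0$ during $[t_0,t_1]$. Up to errors
$\lesssim\kappa h_0$, with $h,\ell,e,x$ evaluated at $t_0$,
\begin{gather*}
t_1-t_0=2\pi h\ell/\Gamma,\qquad p(t_1)=\Gamma he,\\
x_k(t_1)-x_k(t_0)=(t_1-t_0)u_k(x)+{\bf 1}_{k=j}\bigl(p(t_0)-p(t_1)\bigr)^\perp/\gamma_j .
\end{gather*}
\end{prop}

\begin{proof}
The estimates below keep all centroids at least $ch_0$ apart. By continuity,
Proposition~\ref{cores} therefore stays in force.

\step{1}{The encounter.}
Write $\zeta=\zeta_j=a+ib$, $\mu=\gamma_j/\Gamma$, and
$w=1/(\bar\zeta^2+\frac14)$. Use the time
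$d\varsigma=\Gamma\,dt/(2\pi h^2)$. A direct computation with the three vortices
$z_\pm,x_j$ gives
\begin{equation}\label{three}
\zeta'=-1+(1+2\mu b)\,w,\qquad(\log h+i\theta)'=i\mu w .
\end{equation}
This system has the first integrals $h^2(1+2\mu b)$ and
$$I=\frac1{2\mu}\log(1+2\mu b)+\log\frac{|\zeta-i/2|}{|\zeta+i/2|}.$$
The other singles enter only through the gradient of their velocity field. As
long as $|\zeta|\le5A$, $\varsigma\le20A$, and $h$ is comparable to $h_0$, they
and the cores perturb (\ref{three}) by $\lesssim Ah_0^2$. The errors accumulated
in $I$, in $\log(h^2(1+2\mu b))$ and in $\theta$ are then $\lesssim h_0^{3/2}$,
provided that $\zeta$ stays away from $\pm i/2$.

For $|b|\le12$ the first term of $I$ is $b+O(\mu)$. For $|\zeta|\ge3$ the second
term is less than $0.4$ in modulus. It follows that $|b|\le11$ and
$|\zeta\pm i/2|\ge e^{-24}$ throughout, and that $h$ changes by a factor
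$1+O(\mu)$. If $b=\pm10$ initially, then $\pm b\ge9$ throughout.

Where $|\zeta|\ge3$ we have $-\frac54\le a'\le-\frac34$. So the trajectory
crosses the line $a=3$ once, transversally. It then spends a time
$\varsigma_*\le\infty$ in the strip $|a|\le3$. If it leaves, it does so
transversally through $a=-3$, and goes on to the line $a=-A$, which we call the
{\it exit}. We follow it in the strip for a time at most $31/|\mu|$. The
function $\min(\varsigma_*,31/|\mu|)$ is continuous on $\ZZ$.

Outside the strip, $\int|w|\,d\varsigma=O(1)$. Inside it, (\ref{three}) gives
$\operatorname{Re}w=1+a'+O(\mu)$. Hence, when $\varsigma_*\le30/|\mu|$,
\begin{equation}\label{turn}
\theta_{\rm exit}-\theta(t_0)=\mu\varsigma_*+O(\mu).
\end{equation}
In that case the first integrals give $h_{\rm exit}/h(t_0)=1+O(1/A)$. The
encounter lasts a physical time $\lesssim Ah_0^2$. The momentum
$p-\gamma_jx_j^\perp$ of the three vortices has time derivative $\lesssim1$, so
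it changes by $\lesssim Ah_0^2$.

\step{2}{Every exit direction occurs.}
Let ${\mathcal C}$ be a crossing continuum. Where $b=\pm10$ initially, we have
$\varsigma_*\le8$. Suppose that $\varsigma_*\le30/|\mu|$ on all of
${\mathcal C}$. Then the change of $\arg(\zeta-i/2)$ from arrival to exit is
continuous on ${\mathcal C}$, and is close to an odd multiple of $\pi$. But it
is close to $\pm\pi$ where $b=\pm10$ initially, which is a contradiction.

By (T1), $\varsigma_*$ therefore ranges exactly over $[1/|\mu|,30/|\mu|]$ on a
subcontinuum. Let $\beta$ be the angle from $e$ to $e^{i\theta_{\rm exit}}$. By
(\ref{turn}), (iii) and (T1), there is a smaller subcontinuum ${\mathcal C}'$ on
which $\beta$ ranges exactly over $[-\kappa,\kappa]$.

\step{3}{The flight.}
Suppose that $\varsigma_*\le30/|\mu|$ and $|\beta|\le\kappa$. Let $t_1$ be the
first time after the exit at which $(x_l-z)\cdot e=Ah_0$. Assume, in a
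continuity argument, that $e^{i\theta}$ stays within $2\kappa$ of $e$ and that
$h$ stays comparable to $h_0$. Then $(z-x_j)\cdot e$ increases from at least
$Ah_0/3$, and $(x_l-z)\cdot e$ decreases to $Ah_0$, both at a rate comparable to
$\Gamma/h_0$. By (ii), the other singles stay at distance at least
$1/(2\Lambda)$ from $z$. Consequently
$$\int^{t_1}_{t_{\rm exit}}\sum_k|z-x_k|^{-2}\,dt\lesssim1/A .$$
So $\log h+i\theta$ changes by $\lesssim1/A\ll\kappa$, which closes the
argument. The dipole displaces each single by $\lesssim h_0/A$, and $\dot z$
equals $\Gamma e^{i\theta_{\rm exit}}/(2\pi h_{\rm exit})$ up to a relative
error $\lesssim1/A$. Together with Step 1, this gives the stated formulas.

The time $t_1$ is continuous, by transversality. At that time,
$$(x_l-z)\cdot e^\perp=-\ell\tan\beta+O(\Lambda^C/A).$$
Thus $\mp\operatorname{Im}\zeta_l>10$ where $\beta=\pm\kappa$. If
$|\operatorname{Im}\zeta_l|\le10$, then
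$h\operatorname{Re}\zeta_l=Ah_0(1+o(1))$. We let $\ZZ'$ be the compact set on
which $\varsigma_*\le30/|\mu|$, $|\beta|\le\kappa$ and
$|\operatorname{Im}\zeta_l(t_1)|\le10$. Applying (T1) to ${\mathcal C}'$
completes the proof.
\end{proof}

It is convenient to assign the momentum of the dipole to the vortex at which it
is arriving. At an arrival at $j$, put
$\hat x_k=x_k+{\bf 1}_{k=j}\,p^\perp/\gamma_j$, so that
$\hat x-x\lesssim h_0$. Up to an error $\lesssim\kappa h_0$, a leg from $j$ to
$l$ then increases $\hat x$ by $hW^{jl}(x)$, where
\begin{equation}\label{W}
W^{jl}_k(x)=\frac{2\pi\ell}\Gamma\,u_k(x)
+({\bf 1}_{k=l}-{\bf 1}_{k=j})\,\frac{\Gamma e^\perp}{\gamma_k}.
\end{equation}
This field is symmetric in $j$ and $l$. Dividing it by $2\pi\ell/\Gamma$ gives
exactly the motion under the strut $(j,l)$. Finally, at every arrival the
Hamiltonian of all the vortices satisfies
\begin{equation}\label{energy}
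H_{\rm all}=\frac{\Gamma^2}{2\pi}\log h+H_{\rm singles}+O(\Lambda^C/A).
\end{equation}

\section{Proof of Theorem \ref{Thm2}}\label{proof2}

We first plan a sequence of struts that keeps the vortices of $J$ near their
trajectories, and then let the dipole carry out the plan. The plan is unstable,
so small errors must be corrected as they arise. For this we place weak {\it
mirror} vortices far away. Their initial positions serve as continuous controls,
each of which is read once by the dipole.

\step{1}{Parameters.}
On configurations near some time, $u_j(x)$, $H(x)$, the fields $W^{il}$ and
their Lipschitz constants are bounded by $N^C$. So are $\dot y_j$ and
$\ddot y_j$. Let $\delta$ be a negative power of $N$ so large that
$N^C\le\delta^{-1/10}$ for the finitely many such exponents in this section. Put
$$
L=\delta^{-20},\qquad m'=L^{-10},\qquad\Lambda=L^{11},\qquad
\eps=\exp(-\lambda^{1/4}),
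$$
and choose $h_0$ as in Section~\ref{scatter}. All parameters except $\eps$ are
powers of $\lambda$, so $\eps$ is small enough for that section when $\lambda$
is large. Choose an even integer $n_*$ such that $\iota=n_*h_0$ lies in
$[L^{-23/2},2L^{-23/2}]$, and set
$$\Delta=\Gamma\iota\delta/L .$$
This is the size of the errors that we shall correct.

\step{2}{The plan.}
Let $\bar x^0_j=y_j(0)$ for $j\in J_\pm$, and put the anchors at their base
points. By (\ref{weakly}) and (\ref{quad}), the moments of this configuration
differ from those of $\bar\omega(0)$ by $O(\lambda^{-1})$. Moving the two
positive anchors changes the two first moments and the second moment
independently. We move them by $O(\lambda^{-1/2})$ so that the moments agree
exactly. Define
$$\hh(x)=h_0\exp\bigl(-2\pi(H(x)-H(\bar x^0))/\Gamma^2\bigr).$$
By Lemma~\ref{dual}(a), $\hh/h_0\in[3/4,4/3]$ on configurations near some time.

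The plan consists of {\it rounds} $k=0,1,\dots$, continued as long as
$(k+1)\delta\le T-2/\lambda$. Suppose that $\bar x^k$ is near time $k\delta$.
For each $j\in J$ choose an orthonormal pair $d_{kj1},d_{kj2}$. We require that
the rays from $\bar x_j^k$ in these directions stay $\sigma^3$ away from the
other vortices of $J$, and that all directions chosen so far make angles of at
least $\delta^3$ with each other. The excluded angles have measure
$O(N\sigma^2+N\delta^2)$, so this is possible. Set
\begin{equation}\label{jump}
\bar x_i^{k+}=\bar x_i^k+n_*\hh(\bar x^k)\sum_{j,o}
\Bigl(\frac{2\pi L}\Gamma u_i(\bar x^k)
-{\bf 1}_{i=j}\frac{\Gamma d_{kjo}^\perp}{\gamma_j}\Bigr).
\end{equation}
The increment is at most $N^C\iota L\le\delta^{100}$.

Let $\phi_j^k=-\gamma_j(y_j(k\delta)-\bar x_j^k)^\perp$ for $j\in J_\pm$. Choose
a clear pair $(i,l)$ for $\bar x^k$ and $\phi^k$ by Lemma~\ref{dual}(c). Let
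$\bar x^{k+1}$ be the result of moving $\bar x^{k+}$ for a time $\delta$ under
the strut $(i,l)$. This motion is a reparametrization of the flow of
$(\hh/h_0)W^{il}$, over a parameter interval of length
$\varsigma_k\le N^C\delta$. Put $n_k=\lfloor\varsigma_k/h_0\rfloor$.

On $J_\pm$ we have $\phi^{k+1}=\phi^k+\delta(F-F^{il})+O(N^C\delta^2)$, where
$F=(F_j)$. The choice of strut gives
$$\sum_j|\phi_j^{k+1}|^2\le\sum_j|\phi_j^k|^2+N^C\delta^2 .$$
By induction, $|\bar x_j^k-y_j(k\delta)|\le N^C\delta^{1/2}\le\sigma/20$. A
strut gives an anchor a speed of at most $1/\pi$, and the other vortices give it
a speed of at most $1/2$. So every $\bar x^k$ is near time $k\delta$, with room
to spare, and the plan is well defined.

\step{3}{The initial data.}
The parameters are $(c_0,c)\in[-1,1]\times Q$, where $Q$ is the cube with
coordinates $c_{kjo}\in[-1,1]$. For each $(k,j,o)$, writing $d=d_{kjo}$, put a
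mirror of circulation $(-1)^om'$ at
$$
\bar x_j^k+Ld+\xi d^\perp,\qquad
\xi=c_{kjo}\,\delta\,\gamma_j\,h_0/\hh(\bar x^k).
$$
Put two partners, each of circulation $-(-1)^om'/2$, at displacements
$\pm L^{-1}d^\perp$ from it. These {\it far} vortices number at most
$\delta^{-2}$, and different triples are at least $L\delta^3/2$ apart. Each
triple has zero circulation and zero first moments. The second moments cancel
between $o=1$ and $o=2$.

Place the vortices of $J$ at $\bar x^0$. Place the dipole with $h=h_0$,
$\theta=0$ and $\zeta_{j_0}=A+10ic_0$, for some $j_0\in J_+$. Move the positive
anchors by $\lesssim h_0$, continuously in $c_0$, so as to cancel the moments of
the dipole. Replace every vortex by a core of radius $\eps$. Since the total
circulation is zero, this does not change the moments. We obtain a family of
smooth Euler solutions with the moments of $\bar\omega(0)$. The whole parameter
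space, with $t_0=0$, is an arrival at $j_0$.

\step{4}{One round.}
The itinerary of the dipole in round $k$ is as follows. For each $(j,o)$ in
turn, it travels to $j$ along a chain of pairs that are clear for $\bar x^k$,
and makes $n_*$ legs back and forth between $j$ and the mirror $(k,j,o)$. It
then travels along such a chain to $i$, and makes $n_k$ legs between $i$ and
$l$. This itinerary does not depend on the parameters.

Let $E_j^k=x_j-\bar x_j^k$, $j\in J$, be the errors at the start of round $k$.
We define compact sets $\ZZ_k$ inductively, starting from the whole parameter
space $\ZZ_0$. Let $\ZZ_k'$ be obtained from $\ZZ_k$ by applying
Proposition~\ref{leg} to the legs of round $k$, and let
$$\ZZ_{k+1}=\bigl\{(c_0,c)\in\ZZ_k'\ \big|\ \max_j|E_j^{k+1}|\le\Delta\bigr\}.$$
We claim that the proposition applies to each leg, that round $k$ lasts a time
$\delta+O(N^C\delta^2)$, and that on $\ZZ_k'$
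\begin{equation}\label{control}
E_j^{k+1}=E_j^k+\Delta\sum_oc_{kjo}\,d_{kjo}+O(N^C\delta\Delta).
\end{equation}

We prove this by induction on the legs. Their total number is
$\lesssim1/h_0$, so the errors in Proposition~\ref{leg} add up to
$\lesssim\kappa$. The legs in the chains of one round move $x$ by
$\lesssim h_0$. Both amounts are far below $\delta^{10}\Delta$.

Consider first the far vortices. The neutral family $J$ induces a velocity
$O(L^{-2})$ at their location, and they induce on each other a velocity
$O(\delta^{-2}m'L)$. By (\ref{W}), the recoil of a mirror is
$O(\iota/m')=O(L^{-3/2})$. So each far vortex stays within $O(L^{-3/2})$ of its
initial position, and each triple keeps a diameter below $3/L$. The triples are
neutral. Hence their contribution to the velocities of $J$, and to
$H_{\rm singles}$, is at most
$$C\delta^{-2}m'L^{-3}+C\delta^{-4}m'^2\log L\le\delta^6\Delta .$$
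By (\ref{energy}) and Proposition~\ref{cores}, it follows that
$h=\hh(x)(1+O(\delta^5\Delta))$ at every arrival. This gives hypothesis (i).

During the round, $x$ stays within $N^C\delta\ll\sigma^3$ of $\bar x^k$. During
the mirror legs it stays within $\Delta+N^C\iota L$ of $\bar x^k$. Hypothesis
(ii) then follows from the choice of the clear pairs and of the directions
$d_{kjo}$. Hypothesis (iii) holds because each leg has nearly the direction
given by the plan.

The segment from $x_j$ to its mirror has length $L+O(\delta^2/L)$ and direction
$e=d+(\xi/L)d^\perp+O(\delta^2/L)$. Therefore
$$-e^\perp=-d^\perp+(\xi/L)\,d+O(\delta^2/L).$$
Sum (\ref{W}) over the mirror legs, with $\hh$ and $u$ frozen at $\bar x^k$. The
result is the increment (\ref{jump}), plus an additional displacement of vortex
$j$ equal to
$$
\sum_on_*\hh(\bar x^k)\,\frac{\Gamma\xi}{L\gamma_j}\,d_{kjo}
=\Delta\sum_oc_{kjo}\,d_{kjo}.
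$$
The error is at most
$$N^C\iota\delta^2/L+N^C\iota L(\Delta+\iota L)\le N^C\delta\Delta .$$
These legs take a time at most $N^C\iota L$.

After the mirror legs, $x$ differs from $\bar x^{k+}$ by at most $3\Delta$. The
last $n_k$ legs are steps of Euler's method, of size $h_0$, for the field
$(\hh/h_0)W^{il}$, perturbed by $O(N^C\delta^5\Delta)$. They cover a parameter
interval of length at most $N^C\delta$. By Gronwall's inequality, the difference
from the plan changes by $O(N^C\delta\Delta)$. The same comparison shows that
these legs take a time $\delta+O(N^C\delta\Delta)$. This proves the claim.

\step{5}{Choice of the parameters.}
On $\ZZ_k$ the functions
$$g_{kjo}=-E_j^k\cdot d_{kjo}/\Delta$$
are continuous, with values in $[-1,1]$. Extend them to the whole parameter
space by Tietze's theorem. By (T2) there is a continuum ${\mathcal C}$, meeting
both $\{c_0=-1\}$ and $\{c_0=1\}$, on which $c=g(c_0,c)$. It is a crossing
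continuum in $\ZZ_0$.

Suppose that ${\mathcal C}$ contains a crossing continuum in $\ZZ_k$. By
Proposition~\ref{leg}, it contains one in $\ZZ_k'$. There the first two terms on
the right of (\ref{control}) cancel, so $|E_j^{k+1}|\le N^C\delta\Delta\le\Delta$.
Hence this continuum lies in $\ZZ_{k+1}$. By induction, some parameter survives
all the rounds. Let $u_\lambda$, with vorticity $\omega_\lambda$, be the
corresponding Euler solution. The clock of the plan differs from the true time by
at most $N^C\delta$. Thus
\begin{equation}\label{track}
\text{the centroids of }J\text{ are near time }t\text{ for all }
t\le T-3/\lambda .
\end{equation}

\step{6}{The limit $\lambda\to\infty$.}
The vortices outside $J_\pm$ have total absolute circulation $o(1)$, so
$\|\omega_\lambda\|_1=M_2+o(1)<M$. At $t=0$ the cores are radial and disjoint.
Hence $\frac12\|u_\lambda\|_2^2$ is the sum of $H_{\rm all}$ and of the
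self-energies, which total
$$O\Bigl(\sum\gamma^2\log(1/\eps)\Bigr)=O(\Gamma^2\lambda^{1/4})=o(1).$$
Also $\Gamma^2\log h_0\to0$. By (\ref{energy}) and Lemma~\ref{dual}(a),
$\|u_\lambda\|_2^2\to E$. This proves (a).

By (\ref{track}), Proposition~\ref{cores}, (\ref{quad}) and (\ref{weakly}),
$\int(\omega_\lambda-\bar\omega)\varphi\to0$ uniformly for $t\le T-3/\lambda$,
for each $\varphi\in C_c^\infty$. The energy bound makes these integrals
Lipschitz in $t$, uniformly in $\lambda$. This proves (b).

The far cores have vanishing moments, lie in $B_{2L}$, and have total absolute
circulation at most $\delta^{-2}m'$. By Lemma~\ref{stress}(i), their norm
$\|\cdot\|_*$ tends to zero. The remainder of
$\omega_\lambda(0)-\bar\omega(0)$ has vanishing moments, is supported in a fixed
disc, is bounded in $L^1$, and tends to zero as distributions. So its norm tends
to zero as well.

Finally, let $\Psi$ be the stream function of $U(0)$. It has Lipschitz constant
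at most $\lambda^C$ and is bounded outside $B$. Applying (\ref{quad}) to $\Psi$,
we get
$$
\int u_\lambda(0)\cdot U(0)=-\int\omega_\lambda(0)\Psi=\|U(0)\|_2^2+o(1).
$$
Here the anchors and the far vortices contribute $o(1)$, and the dipole
contributes $O(\lambda^Ch_0)$. Both energies tend to $E$, so
$\|u_\lambda(0)-U(0)\|_2\to0$. The last assertion of Proposition~\ref{approx}
now gives (c). \qed

\section{The classical regularizations}

We prove Proposition~\ref{schemes}. In each case the energy
$\|u\|_2^2+\alpha^2\|\nabla u\|_2^2$ is bounded by $CE$, which gives the
uniform bound in $L^2$.

For (R1), fix $k$ and let the data converge weakly in ${\mathcal D}$. It
suffices to show that the solutions are precompact, with limits in a uniqueness
class. In case (a) this follows from the Aubin-Lions lemma and the uniqueness of
two-dimensional Leray solutions. In case (b) the potential vorticities are
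bounded measures. The kernel $(1-\alpha^2\triangle)^{-1}K$ is bounded,
log-Lipschitz, and vanishes at infinity. Hence the velocities converge locally
uniformly along a subsequence, and the limit is a weak solution with the
limiting measure as datum. Such solutions are unique \cite{OS}. In case (c) the
mollified data are bounded in every $H^s$ and their potential vorticities are
bounded in $L^1\cap L^\infty$. The global smooth solutions then obey uniform
bounds, and smooth solutions are unique.

For (R2), let $u$ be the smooth Euler solution, and let $u'$ solve (\ref{avg})
with the smooth data prescribed by the scheme. Test (\ref{avg}) with $u$, and
use the energy identities of both solutions. For
${\mathcal E}=\|u'-u\|_2^2+\alpha^2\|\nabla(u'-u)\|_2^2$ this gives the
classical estimate (compare \cite{LT})
$$\dot{\mathcal E}\le C(u)\,({\mathcal E}+\alpha^2+\nu).$$
The only term with two derivatives of $u'$ on one factor is
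$\alpha^2\int\nabla u':(u\cdot\nabla)\nabla u'$, and it vanishes. Since
${\mathcal E}(0)\to0$, (R2) follows. \qed

\appendix
\section{Confinement of vortex cores}\label{app}

We prove Proposition~\ref{cores}. Confinement for times that are powers of
$1/\eps$ is due to Meyer \cite{Mey}. We need constants that are polynomial in
$P$, so we give a direct argument. Here $X\lesssim Y$ means $|X|\le P^CY$. Put
$R=\eps^{1/4}$. We assume, in a continuity argument, that each core stays within
$R$ of its centroid.

\step{1}{The shape of one core.}
Let $\varpi_j$ be the $j$th core divided by $\gamma_j$. Let $w\in{\mathbb C}$ be
the difference of two independent points with law $\varpi_j(t)$. A subscript $0$
refers to time zero, when $|w|\le2\eps$. The Riesz rearrangement inequality
gives
$$g(s):={\mathbb P}(|w|\ge s)-{\mathbb P}_0(|w|\ge s)\ge0 .$$
The same is true with $w$ replaced by $Sw$ in the first term, for any
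$S\in SL_2(\R)$. Set
$$D_j={\mathbb E}\log|w|-{\mathbb E}_0\log|w|=\int_0^\infty g(s)\,\frac{ds}s .$$
Then ${\mathbb P}(|w|>4\eps)\le2D_j$. Write ${\mathbb E}'$ for the expectation
restricted to $\{|w|\le4\eps\}$, and $V={\mathbb E}_0|w|^2\le4\eps^2$.
Integrating the two forms of Riesz's inequality against $2s\,ds$ gives
$$
{\mathbb E}'|w|^2\le V+32\eps^2D_j,\qquad
{\mathbb E}'|Sw|^2\ge V-8\eps^2D_j .
$$
For any $a\ge0$ and $\beta$ there is an $S$ with
$|Sw|^2=\cosh a\,|w|^2-\sinh a\,\operatorname{Re}(e^{i\beta}w^2)$. Choosing
$\beta$ optimally and $a=\sqrt{D_j}$, we obtain
$|{\mathbb E}'w^2|\le C\eps^2\sqrt{D_j}$; this bound is trivial if $D_j\ge1$.
Since ${\mathbb E}w^2=2\int(x-x_j)^2d\varpi_j$, it follows that
\begin{equation}\label{quadrupole}
\Bigl|\int(x-x_j)^2d\varpi_j\Bigr|+\int|x-x_j|^3d\varpi_j
\le C\bigl(\eps^2\sqrt{D_j}+\eps^3+R^2D_j\bigr).
\end{equation}

\step{2}{Conservation of energy.}
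Let $D$ be the supremum of $\sum D_j$ up to the present time, and let
${\mathcal Q}=\eps^2\sqrt D+\eps^3+R^2D$. In complex notation, the interaction
kernels between different cores are holomorphic functions or their real parts.
Expand them to second order about the centroids and use (\ref{quadrupole}). This
shows that $\dot x_j-u_j(x)\lesssim{\mathcal Q}$, and that the interaction
energy differs from $H(x)$ by $\lesssim{\mathcal Q}$. The first estimate also
gives $H(x(t))-H(x(0))\lesssim{\mathcal Q}$.

The self-energy of core $j$ has decreased by $\gamma_j^2D_j/4\pi$, and the total
energy is conserved. Hence $D\lesssim{\mathcal Q}$. For $K_0$ large this implies
$D\lesssim\eps^3$ and ${\mathcal Q}\lesssim\eps^3$, which proves the last two
assertions of the proposition.

\step{3}{The supports.}
By Step 1, all of $\varpi_j$ except a mass $2D$ lies in one disc of radius
$4\eps$. The center of this disc is within $5\eps$ of $x_j$. The remaining mass
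has density at most $C\eps^{-2}$. By the inequality
$\|K*f\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}$, it induces a velocity
$\lesssim\sqrt D/\eps\lesssim R^2$. Therefore a particle at $x_j+y$, with
$R/2\le|y|\le R$, satisfies
$$\dot y=\gamma_jK(y)+(\nabla q)^\perp(t,y)+O(P^CR^2).$$
Here $q(t,\cdot)$ is the quadratic Taylor term, at $x_j$, of the stream function
of the other point vortices. Its coefficients and their time derivatives are
$\lesssim1$. Along the particle, the function
$$\frac{\gamma_j}{2\pi}\log|y|+q(t,y)$$
has time derivative $\lesssim R$. To pass from $|y|=R/2$ to $|y|=3R/4$ it would
have to change by at least $|\gamma_j|/20$. This is impossible in a time $P$
when $K_0$ is large. So each core stays within $3R/4$ of its centroid, which
closes the continuity argument. \qed

\end{document}
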